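# Volume-preserving bi-Lipschitz stability under a lower Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^n$ have $\mathrm{Ric}\ge n-1$ and volume at least $(1-\varepsilon)\,\mathrm{vol}\,\mathbb S^n$, with $\varepsilon$ small. We construct a $(1+C(n)\varepsilon)$-bi-Lipschitz diffeomorphism $\mathbb S^n\to M$ that preserves normalized volume. No other curvature bound is assumed. Thus E. Milman's contraction conjecture, which is false for $n\ge3$, holds near maximal volume up to an error linear in the volume deficit, and this rate is optimal. We also construct almost isometric, volume-preserving charts at every regular point of a noncollapsed Ricci limit space.

## 1. Introduction

E. Milman [Mi] conjectured that every metric on $\mathbb S^n$ with $\mathrm{Ric}\ge n-1$ is the image of the unit sphere under a $1$-Lipschitz map preserving normalized volume. The following is known.

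- Serres [Se] proved this for $C^{5,\alpha}$-small perturbations of a round two-sphere of radius less than one. Ge and Serres [GS] obtained a perturbative result in all dimensions.
- Aryan, Han and Zhu [AHZ] proved the conjecture for $n=2$, and for strictly convex hypersurfaces of $\mathbb S^{n+1}$.
- The conjecture is false for $n=3$ (Lin, Wang and Xu [LWX]) and for $n\ge4$ (Aryan [Ar]).

For $n\ge3$ it remains to ask what Lipschitz bound Ricci curvature does give. A Lipschitz bound on a diffeomorphism with Jacobian near one is a bi-Lipschitz bound, so this question meets an older one.

If $\mathrm{Ric}\ge n-1$ and the volume is almost maximal, then $M$ is Gromov–Hausdorff close to $\mathbb S^n$ (Colding [Co]), with a rate $\varepsilon^{\beta(n)}$ (Aubry [Au]). It is also diffeomorphic and uniformly bi-Hölder equivalent to $\mathbb S^n$ (Cheeger and Colding [CC2]). Whether such bi-Hölder results can be made bi-Lipschitz is a problem going back to [CC2]; see [Na]. The natural maps do not work: the eigenfunction map is bi-Hölder but not uniformly bi-Lipschitz (Wang and Zhao [WZ]). Almost isometries were known under lower *sectional* curvature bounds [BGP], with recent quantitative versions in [Q].

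**Theorem A.** *For each $n\ge2$ there are $\varepsilon_n,C_n>0$ with the following property. Let $(M^n,g)$ be closed and connected, with $\mathrm{Ric}\ge n-1$ and $\mathrm{vol}\,M\ge(1-\varepsilon)\,\mathrm{vol}\,\mathbb S^n$, where $0<\varepsilon\le\varepsilon_n$. Then there is a diffeomorphism $T:\mathbb S^n\to M$ that preserves normalized volume and satisfies*
$$(1-C_n\varepsilon)\,g_{\rm can}\le T^*g\le(1+C_n\varepsilon)\,g_{\rm can}.$$
*For each $n\ge3$ there are such metrics on $\mathbb S^n$, with $\varepsilon\to0$, for which every map from the unit sphere preserving normalized volume has Lipschitz constant at least $1+c_n\varepsilon$, where $c_n>0$.*

Three consequences are immediate.

1. $d_{GH}(M,\mathbb S^n)\le C\varepsilon$.
2. By min–max, $|\lambda_k(M)/\lambda_k(\mathbb S^n)-1|\le C\varepsilon$ for *all* nonzero Laplace eigenvalues, with $C$ independent of $k$.
3. Milman's contraction exists if, for some $\rho<1$, we have $\mathrm{Ric}\ge(n-1)\rho^{-2}$ and $\mathrm{vol}\,M\ge(1-c(n)(1-\rho))\rho^n\,\mathrm{vol}\,\mathbb S^n$. This contains the theorem of [Se].

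There is also a local statement. Write $\mathbb B_r$ for the Euclidean ball.

**Theorem B.** *For $n\ge 2$ and $\delta>0$ there is $\varepsilon>0$ with the following property. Let $M^n$ be complete, with $\mathrm{Ric}\ge-\varepsilon$ and $\mathrm{vol}\,B_1(o)\ge(1-\varepsilon)|\mathbb B_1|$. Then there is a smooth, volume-preserving, $(1+\delta)$-bi-Lipschitz embedding $\mathbb B_{1/1000}\to M$ whose image contains $B_{1/2000}(o)$.*

Rescaling, volume convergence and Arzelà–Ascoli give two corollaries. Every regular point of a noncollapsed Ricci limit space has, for each $\delta>0$, an open neighbourhood with a measure-preserving $(1+\delta)$-bi-Lipschitz chart. A complete manifold with $\mathrm{Ric}\ge0$ and asymptotic volume ratio close to one is $(1+\delta)$-bi-Lipschitz to $\mathbb R^n$.

We recall, but have not been able to verify, a 2026 announcement by OpenAI of bi-Lipschitz charts at regular points with a dimensional constant. We therefore claim no priority for the bare existence of charts. The new assertions are Theorem A and, in Theorem B, the constant tending to one and the preservation of volume.

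**Method.** Harmonic coordinates degenerate from one scale to the next at a rate given by a positive quadratic form $\mathcal P$. This rate is not summable over scales, whereas the Bishop–Gromov drop $D$ is. We show that $D$ grows quadratically in the directions where $\mathcal P$ is large. The degeneration can then be undone by a measure-preserving flow, up to two errors. One is bounded by $D$. The other is passed to the next scale, where it contracts.

Following a Moser flow [Mo] across scales is the idea of [KM, Se]. Proposition 3.1(d) is a directional form of the sharp cone-splitting theorem of Cheeger, Jiang and Naber [CJN].

## 2. Setting and standard facts

We work in dimension $m\ge2$. The notations $\lesssim$ and $O(\cdot)$ allow constants depending only on $m$, and $o(1)$ tends to zero uniformly as $\varepsilon\to0$. Sums over radii run over integer powers of $2$. Averages are written $\operatorname{av}$. For symmetric forms we write $q(v)=q(v,v)$. The relation $q'=O(q)$ means $\pm q'\lesssim q$, and it implies $|q'(v,w)|\lesssim\sqrt{q(v)q(w)}$.

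In Sections 2–5 we assume the following, with $\varepsilon$ sufficiently small.

> **(H)** The ball $B_{100}(o)$ in a smooth $m$-manifold has compact closure and $\mathrm{Ric}\ge-\varepsilon$. We have $\mathrm{vol}\,B_r(x)\ge(1-\varepsilon)|\mathbb B_r|$ whenever $d(o,x)+r\le100$. The map $u:B_{100}(o)\to\mathbb R^m$ is harmonic, and its Gram matrix $\Gamma=(\langle\nabla u^i,\nabla u^k\rangle)$ satisfies $\operatorname{av}|\Gamma-I|\le\varepsilon$.

Put $G(x,r)=\operatorname{av}_{B_r(x)}\Gamma$. We use volume comparison, the mean value inequality, the Cheng–Yau gradient estimate and the following local facts.

**(F1)** $\Gamma\le(1+C\varepsilon)I$ on $B_{90}(o)$. To see this, apply Bochner's formula and the mean value inequality to $(|\nabla(a\cdot u)|^2-1)_+$ for unit $a$.

**(F2)** (Transformation and canonical Reifenberg theorems [CJN, §7].) The map $u$ is a diffeomorphism from $B_{20}(o)$ onto an open set. For $x\in B_{20}(o)$ and $r\le32$, the map $G(x,r)^{-1/2}(u-u(x))$ is an $o(1)r$-Gromov–Hausdorff approximation from $B_r(x)$ to $\mathbb B_r$, and its image contains $\mathbb B_{(1-o(1))r}$. On $B_r(x)$ its Gram matrix is at most $(1+o(1))I$ and is $o(1)$-close to $I$ in mean. In particular, $G(x,r)$ and $G(x,s)$ agree within the factor $2\max(r/s,s/r)^{1/100}$.

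**(F3)** For a finite measure $\mu$ on such a ball $B_r$, there is a solution of $\Delta v=\mu$ with $\int_{B_r}(|v|+r|\nabla v|)\lesssim r^2|\mu|(B_r)$. This is Stampacchia's estimate [St], which needs only the Sobolev inequality.

**(F4)** There are cutoffs between $B_r$ and $B_{2r}$ with Laplacian $O(r^{-2})$ [CC1]. Put
$$Q(f)=|\nabla^2f|^2+(\mathrm{Ric}+2\varepsilon g)(\nabla f,\nabla f).$$
For harmonic $f$, Bochner's formula gives $|\Delta|\nabla f|^2|\le2Q(f)$. It also gives, for any constant $c$,
$$r^2\operatorname{av}_{B_r}Q(f)\lesssim\operatorname{av}_{B_{2r}}\big(\big||\nabla f|^2-c\big|+\varepsilon r^2|\nabla f|^2\big).\tag{2.1}$$

Let $\mathcal L_0$ be the space of constants and $\mathcal L_1$ the space of functions $a\cdot u+c$.

**Lemma 2.1.** *Let $x\in B_{10}(o)$ and $w\in L^1(B_1(x))$. Put $e_k(r)=\inf_{\ell\in\mathcal L_k}\operatorname{av}_{B_r(x)}|w-\ell|$, and let $\alpha(r)$ be the same infimum over harmonic functions on $B_r(x)$. Then for $k=0,1$ and $r\le1$,*
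$$e_k(r)\lesssim r^{k+3/4}e_k(1)+\sum_{r\le R\le1}(r/R)^{k+3/4}\alpha(R).$$

*Proof.* There is a dyadic $\theta=\theta(m)$ such that $e_k(\theta R)\le\theta^{k+3/4}e_k(R)$ whenever $w$ is harmonic on $B_R(x)$. For $k=0$ this is the gradient estimate. For $k=1$ it follows by compactness: as $\varepsilon\to0$, the normalized maps of (F2) converge to Euclidean coordinates, and normalized harmonic functions subconverge locally uniformly to Euclidean harmonic functions [AH]. For general $w$ we obtain $e_k(\theta R)\le\theta^{k+3/4}e_k(R)+C\alpha(R)$. Now iterate. ∎

## 3. How harmonic coordinates degenerate

For $x\in B_{10}(o)$ let $b_x=d(x,\cdot)^2/2$, and let $\mu_x$ be the measure $m\,\mathrm{vol}-\Delta b_x$. Define
$$\sigma(x,r)=r^{-m}|\mu_x|(B_r(x))+\varepsilon r^2,\qquad D(x,r)=\sum_{s\le16}\min(r/s,s/r)^{1/10}\sigma(x,s).$$
Define quadratic forms on covectors $a$ by
$$P(x,r)(a)=r^2\operatorname{av}_{B_r(x)}Q(a\cdot u),\qquad\mathcal P=P+DG.$$

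**Proposition 3.1.** *Let $x,y\in B_{10}(o)$ and $r\le R\le1$.*

(a) $\sum_{s\le1}D(x,s)\lesssim\varepsilon$, *and* $D(x,s)\le\max(r/s,s/r)^{1/10}D(x,r)$.

(b) $\mathcal P(x,R)\lesssim(R/r)^{1/8}\,\mathcal P(x,r)$.

(c) $\operatorname{av}_{B_r(x)}\big||\nabla(a\cdot u)|^2-G(x,r)(a)\big|\lesssim\mathcal P(x,r)(a)$.

(d) *If $d(x,y)\le r\le1/8$ and $v=(u(y)-u(x))/r$, then*
$$\mathcal P(x,r)\big(G(x,r)^{-1}v\big)\lesssim D(x,r)+D(y,r).$$

*Proof.* Fix $x$, omit it from the notation, and assume $u(x)=0$. Write $Ew=\langle\nabla b,\nabla w\rangle$, $f=a\cdot u$ and $|a|_r^2=G(r)(a)$. By (2.1), $P(r)\le o(1)G(r)$, and $P(r)\lesssim\varepsilon I$ for $1/4\le r\le 1$.

For Lipschitz $w$ and almost every $s$, the coarea formula gives
$$s\frac{d}{ds}\int_{B_s}w=\int_{B_s}(mw+Ew)-\int_{B_s}w\,d\mu.\tag{3.1}$$
Taking $w=1$ and using (H), we get $\int_0^{32}s^{-m}\mu(B_s)\,ds/s\lesssim\varepsilon$. By Laplacian comparison, the negative part of $\mu$ has mass $O(\varepsilon s^{m+2})$ on $B_s$. Hence $\sum_{s\le16}\sigma(s)\lesssim\varepsilon$, which proves (a).

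*Step 1: the top scale.* Let $k=b-|u|^2/2$. By (F1), $k\ge-C\varepsilon$ on $B_4$. The map $u$ is injective there and has Jacobian at most $1+C\varepsilon$. By (H), its image has volume at least $(1-C\varepsilon)|\mathbb B_4|$. Rearrangement and volume comparison give
$$\int_{B_4}|u|^2\ge(1-C\varepsilon)\int_{\mathbb B_4}|y|^2\,dy\ge\int_{B_4}2b-C\varepsilon.$$
Also $\Delta k=m-\operatorname{tr}\Gamma-\mu$ has mass $O(\varepsilon)$. Using (F3), the gradient estimate and the identity $Eu-u=\langle\nabla k,\nabla u\rangle+(\Gamma-I)u$, we obtain
$$\operatorname{av}_{B_4}|k|\lesssim\varepsilon,\qquad\operatorname{av}_{B_1}|Eu-u|\lesssim\varepsilon.\tag{3.2}$$

*Step 2: smoothing $b$.* For $r\le4$, (F3) gives a function $\tilde b$ on $B_{4r}$ with $\Delta\tilde b=m$ and
$$\operatorname{av}_{B_{4r}}\big(|\tilde b-b|+r|\nabla(\tilde b-b)|\big)\lesssim r^2\sigma(4r).\tag{3.3}$$
The function $\tilde b-mt^2/2$ is harmonic on $B_{4r}\times\mathbb R$, so $|\nabla\tilde b|\lesssim r$ on $B_{2r}$. Since $|\nabla b|^2=2b$, the function $|\nabla\tilde b|^2/2-\tilde b$ has mean absolute value $O(r^2\sigma(4r))$ there. Its Laplacian is $|\nabla^2\tilde b-g|^2+\mathrm{Ric}(\nabla\tilde b,\nabla\tilde b)$. Testing with a cutoff gives
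$$\operatorname{av}_{B_r}\big(|\nabla^2\tilde b-g|^2+(\mathrm{Ric}+2\varepsilon g)(\nabla\tilde b,\nabla\tilde b)\big)\lesssim\sigma(4r).\tag{3.4}$$

*Step 3: an approximate Euler identity.* We have
$$\Delta\langle\nabla\tilde b,\nabla f\rangle=2\langle\nabla^2\tilde b-g,\nabla^2f\rangle+2\mathrm{Ric}(\nabla\tilde b,\nabla f).$$
By (3.3), (3.4), Cauchy–Schwarz and (F3), the function $w=Ef$ satisfies
$$\alpha(R)\lesssim R\big(\sqrt{\sigma(4R)P(R)(a)}+\sigma(4R)|a|_R\big).$$
Define $D_0\le D$ like $D$, with exponent $1/3$ in place of $1/10$. Set
$$e(a)=\Big(D_0(r)\sum_{r\le R\le1}(r/R)^{1/2}P(R)(a)\Big)^{1/2}+D_0(r)|a|_r.$$
By Lemma 2.1 and (3.2), $Ef$ is within $Cr\,e(a)$ of $\mathcal L_1$ in mean on $B_r$. The $L^2(B_r)$ projection onto $\mathcal L_1$ is uniformly bounded in $L^1$, by (F2). Write the projection of $Eu$ as $\Lambda u+c$. The matrix $\Lambda$ is bounded in the norm given by $G(r)$.

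Let $\varphi_s=(s^2/2-b)_+$. Then $\int_{B_s}Ef=-\int\langle\nabla\varphi_s,\nabla f\rangle=0$. Integrating (3.1) for $w=f$ from $s=0$, we get
$$\operatorname{av}_{B_r}Ef=0,\qquad|\operatorname{av}_{B_r}f|\lesssim rD_0(r)|a|_r.\tag{3.5}$$
So the constant $c$ can be dropped:
$$\operatorname{av}_{B_r}|a\cdot(Eu-\Lambda u)|\lesssim r\,e(a).\tag{3.6}$$

*Step 4: proof of (b).* With $f'=a'\cdot u$, define
$$H_s(a,a')=s^{-m-2}\int_{B_s}ff',\qquad S_s(a)=s^{-m-2}\int\varphi_s^2\,Q(f),$$
$$K_s(a,a')=s^{-m-2}\int_{B_s}f'Ef=s^{-m-2}\int\varphi_s\langle\nabla f,\nabla f'\rangle.$$
Then $H_s$ is comparable to $G(s)$, and $P(s/2)\lesssim S_s\lesssim P(s)$. Moreover,
$$s\,\partial_sH_s=2(K_s-H_s)+O(\sigma(s)G(s)),\qquad s\,\partial_sK_s=S_s+O(\sigma(s)G(s)).$$
The first identity is (3.1). For the second, take $w=|\nabla f|^2$, integrate $\operatorname{div}(\varphi_sw\nabla b)$, and use $\int\varphi_sEw=\frac12\int\varphi_s^2\Delta w$. Solving for $K-H$ gives
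$$K_r-H_r=z_r+O(D_0(r)G(r)),\qquad z_r:=\int_0^r(s/r)^2S_s\,\frac{ds}s.\tag{3.7}$$
Note that $P(r/4)\lesssim z_r\le o(1)G(r)$.

For $s\in[r/2,r]$ we have $z_s\le4z_r$. With $a^*=\Lambda^Ta-a$, equations (3.6) and (3.7) give
$$z_s(a,a')=H_s(a^*,a')+O(e(a)|a'|_r).\tag{3.8}$$
Taking $a'=a^*$ shows that $|a^*|_r\le o(1)\sqrt{z_r(a)}+Ce(a)$. In particular $\Lambda=I+o(1)$.

Next take $a'=a$, subtract (3.8) at $s=r/2$ from (3.8) at $s=r$, and use $H_r-H_{r/2}=O(z_r+D_0G)$. This gives
$$|z_r(a)-z_{r/2}(a)|\le o(1)z_r(a)+Ce(a)|a|_r.$$
By Young's inequality, for any fixed $\tau>0$, small $\varepsilon$ and dyadic $r\le1$,
$$\pm(z_r-z_{r/2})\le\tau\sum_{r\le R\le1}(r/R)^{1/2}z_R+C_\tau D_0(r)G(r).\tag{3.9}$$

Put $\tilde z_r=\sum_{r\le R\le1}(r/R)^{1/4}z_R$. Summing (3.9) with these weights yields
$$\tilde z_r\le\tilde z_{r/2}+C\tau\tilde z_r+C_\tau D(r)G(r).$$
Also $\tilde z_{r/2}=z_{r/2}+2^{-1/4}\tilde z_r$. For small $\tau$ it follows that
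$$\tilde z_r\le Cz_r+C_\tau DG,\qquad\tilde z_r\le2^{1/10}\tilde z_{r/2}+C_\tau DG.\tag{3.10}$$

By definition, $z_r\le z_{r/2}/4+CP(r)$. Combine this with (3.9) and the first inequality of (3.10), and fix $\tau$ small. We get $\tilde z_r\lesssim\mathcal P(r)$. Since $D(s)G(s)\lesssim(s/r)^{0.11}D(r)G(r)$ for $s\ge r$, iterating the second inequality of (3.10) gives $\tilde z_R\lesssim(R/r)^{1/8}\mathcal P(r)$. This proves (b) for dyadic radii, and hence for all radii. We have also shown
$$z_r\lesssim\mathcal P(r),\qquad e(a)\lesssim\sqrt{D(r)\mathcal P(r)(a)}.\tag{3.11}$$

*Step 5: proof of (c).* Apply Lemma 2.1 with $k=0$ and $w=|\nabla f|^2$. Here $\alpha(R)\lesssim P(R)(a)$ by (F3) and (F4), and $e_0(1)\lesssim\varepsilon|a|_1^2\lesssim\mathcal P(1)(a)$. Now sum using (b).

*Step 6: proof of (d).* Put $h=(b_x-b_y)/r$, $\bar D=D(x,r)+D(y,r)$ and $\bar\sigma(R)=\sigma(x,R)+\sigma(y,2R)$. For $R\ge r$ we have $|h|\lesssim R$ on $B_R(x)$. By (F3), the function $w=h$ therefore satisfies
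$$\alpha(R)\lesssim\min\big(R,\;R^2\bar\sigma(R)/r\big)\le R\sqrt{R\bar\sigma(R)/r}.$$
Likewise, (3.2) at $x$ and $y$ gives $e_1(1)\lesssim\sqrt{\varepsilon/r}$. By Lemma 2.1, some $\ell=a\cdot u+c$ satisfies $\operatorname{av}_{B_{8r}(x)}|h-\ell|\lesssim r\sqrt{\bar D}$.

Rescale the metric and change $u$ linearly so that $r=1$ and $G(x,1)=I$. Then $|a|\lesssim1$. By Step 2, $\tilde h=\tilde b_x-\tilde b_y$ is harmonic on $B_8(x)$, is $O(\bar D)$-close to $h$ in $W^{1,1}$, and has $\operatorname{av}Q(\tilde h)\lesssim\bar D$. Applying the gradient estimate and (2.1) to $\tilde h-\ell$ gives
$$\mathcal P(x,1)(a)\lesssim\bar D,\qquad\operatorname{av}_{B_2(x)}|\nabla(h-\ell)|\lesssim\sqrt{\bar D}.$$

Write $\equiv$ for equality up to $O(\sqrt{\bar D})$. Every symmetric matrix $Z=O(\mathcal P)$ satisfies $Za\equiv0$. Average the identity $\langle\nabla h,\nabla u\rangle=E_xu-E_yu$ over $B_1(y)$. Use (c), then (3.5) at $y$, and (3.6) at $x$ with radius $2$. The result is
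$$a\equiv G(y,1)a\equiv\Lambda v.$$
By (3.8) and (3.11), $(\Lambda-I)H_2a\equiv z_2a\equiv0$. By (c) and (3.7), $H_2=k_0I+O(\mathcal P)$ for a scalar $k_0$ comparable to one. Hence $\Lambda a\equiv a$. Since $\Lambda=I+o(1)$, we conclude that $v\equiv a$, and so $\mathcal P(x,1)(v)\lesssim\bar D$. ∎

## 4. Cells

Identify $B_{20}(o)$ with its image under $u$. Its volume is then $\nu\,dy$, with $\nu=(\det\Gamma)^{-1/2}$.

Fix a small dyadic $r_0=r_0(m)$. We will choose a large dyadic $L$, then a large $A$, and finally $\varepsilon$, all depending only on $m$. Until §5.3, implicit constants do not depend on $L$ or $A$. Constants $C_L$ may depend on $L$ but not on $A$.

Let $r=r_j=r_0L^{-j}$. The *cells of level $j$* are indexed by the points $z_c$ of a maximal $r$-separated subset of $B_9(o)$. For each cell define the ellipsoid
$$\Omega_c=\{y:\ G(z_c,r)^{-1}(y-z_c,y-z_c)<(100mr)^2\}.$$
Choose $x_c\in\Omega_c$ with $d_c:=D(x_c,r)\le2\inf_{\Omega_c}D(\cdot,r)$. Define forms on vectors, and a weight, by
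$$g_c=G(x_c,r)^{-1},\qquad p_c(v)=\mathcal P(x_c,r)(g_cv),$$
$$\omega_c(y)=d_c+r^{-2}p_c(y-x_c),\qquad W_c(y)=p_c+L^2\omega_c(y)\,g_c.$$

*Cell coordinates* are affine coordinates centred at $z_c$ in which, after rescaling lengths by $r^{-1}$, we have $g_c=I$ and $p_c=\operatorname{diag}(p_1\ge\dots\ge p_m)$. Put $\eta_c=p_1$ and $\square_c(t)=(-t,t)^m$, and write $y=(y_1,y')$.

By (F2), the sets $\Omega_c$ of one level have bounded overlap. There is a partition of unity $\chi_c$, supported in $\square_c(3)$, with bounded derivatives in cell coordinates. Each step below loses a boundary collar of width $O(r_j)$. Since $r_0$ is small, everything is defined on $B_6(o)$, and we ignore these collars.

**Lemma 4.1.** *Let $c$ be a cell of radius $r$.*

(i) *We have $d_cg_c\le p_c$ and $\eta_c\lesssim\varepsilon$. On $\Omega_c$ we have $\omega_c\lesssim\min(\eta_c,D(\cdot,r))$.*

(ii) *If $c'$ has the same level and $\Omega_{c'}$ meets $\Omega_c$, then $g_{c'}-g_c=O(p_c)$. If $c'$ has the preceding level and $\square_{c'}(7)$ meets $\Omega_c$, then $\pm(g_{c'}-g_c)\le C_Lp_c$, and $W_{c'}\lesssim L^{1/8}W_c$ on $\Omega_c$.*

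(iii) *There are $\theta=\theta(m)>0$ and $\xi\in(-1,1)^{m-1}$ such that $D(y,r)\gtrsim\eta_c$ whenever $y\in\square_c(6)$ and $|y'-\xi|\le2\theta$.*

*Proof.* Let $G,\mathcal P$ be the forms at $(x_c,r)$. Let $G'$ be the average of $\Gamma$ over a ball of radius $R\ge r$ at distance $O(R)$ from $x_c$, with $R/r$ bounded. By Proposition 3.1(b) and (c), $\pm(G'-G)\le C(R/r)\,\mathcal P$, with a constant depending on $R/r$. Since $\mathcal P\le o(1)G$, the Neumann series gives
$$\pm(G'^{-1}-g_c)\le C(R/r)\,p_c,\qquad\mathcal P(G'^{-1}v)=(1+o(1))\,p_c(v).\tag{4.1}$$
This proves the bounds on $g_{c'}-g_c$. Proposition 3.1(d) at radius $Cr$, together with the choice of $x_c$, gives $\omega_c\lesssim D(\cdot,r)\lesssim\varepsilon$ on $\Omega_c$. Part (i) follows.

In the second case of (ii), $\Omega_c\subset\Omega_{c'}$ because $L$ is large. So $d_{c'}\le2D(x_c,Lr)\le2L^{1/10}d_c$. Also $P(x_{c'},Lr)\lesssim P(x_c,CLr)\lesssim L^{1/8}\mathcal P$. By (4.1), $p_{c'}\lesssim L^{1/8}p_c$. Finally, (i) for $c'$ gives
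$$\omega_{c'}(y)\lesssim\omega_{c'}(x_c)+r^{-2}p_{c'}(y-x_c)\lesssim L^{1/8}\omega_c(y).$$

For (iii), use cell coordinates. By Proposition 3.1(b), the integral of $\sum_iQ(y_i)$ over $\square_c(7)$ is $O(\eta_c)$. There are $\gtrsim\theta^{1-m}$ disjoint tubes $\{|y'-\xi|<4\theta\}$ in this cube, so one carries mass $O(\theta^{m-1}\eta_c)$. For $y$ as in (iii), that tube contains $B_\theta(y)$, by (F2). Thus $P(y,\theta)\lesssim\theta\eta_cI$. Proposition 3.1(b) at $y$ now gives
$$\eta_c\lesssim d_c+\|P(y,C)\|\lesssim\theta^{7/8}\eta_c+C_\theta D(y,1).$$
Choose $\theta$ small enough to absorb the first term on the right. ∎

**Approximate densities.** Let $\Pi_jf=\sum_c\chi_cf_c$, summed over cells of level $j$, where $f_c=\int\chi_cf\,dy\big/\int\chi_c\,dy$. Set $\rho_j=\Pi_j\nu$.

**Lemma 4.2.** *There is a smooth vector density $V$ with $\operatorname{div}V=\rho_j-\rho_{j+1}$ such that, in the coordinates of each cell $c$ of level $j+1$,*
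$$\|\rho_j-1\|_{C^4(\Omega_c)}+\|\rho_{j+1}-1\|_{C^4(\Omega_c)}+\|V\|_{C^4(\Omega_c)}\le C_L\eta_c.$$

*Proof.* On a ball of radius $CL$ in these coordinates, Proposition 3.1(b) and (c) give
$$\int|\nu-1|\,dy=\int\big|1-\sqrt{\det\Gamma}\big|\,d\mathrm{vol}\le C_L\eta_c.$$
This bounds the densities. Next,
$$\rho_{j+1}-\rho_j=\sum_{\text{level }j}\Pi_{j+1}\big[\chi_{c'}(\nu-\nu_{c'})\big]-\sum_{\text{level }j+1}\chi_{c'}\big(\rho_j-(\rho_j)_{c'}\big).$$
Each summand is smooth, is compactly supported in $\square_{c'}(4)$, and has integral zero. Those whose cubes meet $\Omega_c$ have $C^4$ norm at most $C_L\eta_c$. By iterated one-dimensional integration, such a function is the divergence of a field supported in the same cube, with comparable bounds. Let $V$ be minus the sum of these fields. ∎

## 5. The construction

At level $j$ define
$$\|v\|_y^2=\sup\{W_c(y)(v):\ y\in\square_c(7)\},$$
$$[k,v,w]_y=\|k\|_y\|v\|_y|w|+\|k\|_y|v|\,\|w\|_y+|k|\,\|v\|_y\|w\|_y.$$
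We construct smooth metrics $h_j$ with volume density $\rho_j$ and the following property. For each cell $c$ of level $j$ and each $y\in\square_c(7)$, in the coordinates of $c$,
$$|(h_j(y)-g_c)(v)|\le A\|v\|_y^2,\qquad|\partial_kh_j(y)(v,w)|\le A\sqrt L\,[k,v,w]_y.\tag{I$_j$}$$

Start with $h_0=\rho_0^{2/m}I$ in the original $u$-coordinates. By (H), $g_c=I+O(\varepsilon)$ at level $0$, and $\rho_0=1+O(\varepsilon)$ in $C^2$. Since $d_c\gtrsim\varepsilon$ at this level, (I$_0$) holds for large $A$.

Now assume (I$_j$). Take $A$ so large that every constant $C_L$ below is at most $A/L$, and put $\beta=L^{1/8}A$.

### 5.1. The correction in one cell

Fix a cell of level $j+1$, use its coordinates, and drop the subscript $c$. In this subsection $\|v\|^2=W(y)(v)$. Passing to the finer scale divides derivatives by $L$. So (I$_j$) and Lemma 4.1(ii) give, on $\Omega$,
$$|(h_j-I)(v)|\lesssim\beta\|v\|^2,\qquad|\partial_kh_j(v,w)|\lesssim AL^{-3/8}[k,v,w].\tag{5.1}$$
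Along the segment from $x$ to $y$ we have $W\le W(y)$, and $\|y-x\|\lesssim L\sqrt{\omega(y)}$. Integrating along this segment gives
$$|(h_j(y)-h_j(x))(v)|\lesssim AL^{-3/8}\|v\|^2.\tag{5.2}$$

The error to be corrected is $\Xi=I-h_j(x)$. With $\kappa=L^2d$, we have $\Xi=O(\beta(p+\kappa I))$. Since $\det h_j=\rho_j^2$ and $|\Xi|^2\le o(1)\eta$, Lemma 4.2 gives $|\operatorname{tr}\Xi|\le C_L\eta$. The traceless form $\Xi^\circ=\Xi-(\operatorname{tr}\Xi)\,e_1\otimes e_1$ therefore differs from $\Xi$ by at most $C_Lp$.

We decompose $\Xi^\circ=K+K^T+J$ so that
$$\operatorname{tr}K=\operatorname{tr}J=0,\quad|J|\lesssim\beta\kappa,\quad|K|\lesssim\beta\eta,\quad|\langle Kw,v\rangle|\lesssim\beta\sqrt{p(w)}\sqrt{(p+\kappa I)(v)}.\tag{5.3}$$
If $\eta\le\kappa$, take $K=0$. Otherwise, let $J$ be the block of $\Xi^\circ$ on the indices with $p_i\le\kappa$. Let $K$ be the lower triangular part of $\Xi^\circ-J$, with the diagonal halved. Then move the trace of $J$ into $K+K^T$ through the $(1,1)$ entry. The bounds follow from $|\Xi^\circ_{ik}|\lesssim\beta\sqrt{(p_i+\kappa)(p_k+\kappa)}$.

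The field $-\chi K(y-x)$ corrects the part $K+K^T$. We now adjust its divergence. Put
$$f=\operatorname{div}\big(\chi V+\chi K(y-x)\big)=\operatorname{div}(\chi V)+\langle\nabla\chi,K(y-x)\rangle.$$
Then $\|f\|_{C^2}\lesssim\beta\eta$ and $|f|\lesssim C_L\eta+\beta\sqrt{\eta\omega}$. Fix $\zeta\in C_c^\infty(-1,1)$ equal to one on $[-\frac12,\frac12]$. Define $q$ and $Y$ by
$$(y_1-x_1)\,q(y)=\zeta(y_1-x_1)\int_{x_1}^{y_1}f(s,y')\,ds,\qquad Y=-\chi K(y-x)+(y_1-x_1)\,q\,e_1.$$
The field $Y$ is supported in $\square(4)$. Since $\omega$ increases with $|y_1-x_1|$, the function $q$ obeys the same two bounds as $f$.

We have $\sqrt\eta\,|y_1-x_1|\le\sqrt\omega$, $\sqrt\eta\,|v_1|\le\|v\|$ and $\sqrt\omega\,|v|\le\|v\|/L$. Together with (5.3), these give
$$|\langle Y,v\rangle|\lesssim\beta\sqrt\omega\,\|v\|,\qquad|\langle\partial_kY,v\rangle|\lesssim\beta\|k\|\|v\|,$$
$$|\langle\partial_k\partial_lY,v\rangle|\lesssim\beta\big(\|k\|\,|l|+|k|\,\|l\|\big)\|v\|.\tag{5.4}$$
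Furthermore,
$$\langle\partial_vY,v\rangle=-\chi\langle Kv,v\rangle-\partial_v\chi\,\langle K(y-x),v\rangle+qv_1^2+(y_1-x_1)(\partial_vq)\,v_1.$$
Each of the last three terms is $O(\beta\sqrt\omega\,|v|\,\|v\|+C_L\|v\|^2)$. Hence
$$2\langle\partial_vY,v\rangle=-\chi\,(\Xi-J)(v)+O(\beta/L)\|v\|^2.\tag{5.5}$$

The remainder $f^*=\operatorname{div}(\chi V)-\operatorname{div}Y$ has integral zero and $C^2$ norm $O(\beta\eta)$. It is supported in $\square(4)\cap\{|y_1-x_1|\ge\frac12\}$, where $\eta\lesssim\omega$. Thus
$$|f^*|+|\nabla f^*|\lesssim\beta\omega.\tag{5.6}$$

We claim that $f^*=\operatorname{div}Y^*$ for a field supported in $\square(5)$, with $\|Y^*\|_{C^1}\lesssim\beta\eta$ and
$$D(\cdot,r_{j+1})\gtrsim\eta\quad\text{within a distance }c(m)>0\text{ of }\operatorname{supp}Y^*.\tag{5.7}$$
First balance the integrals of $f^*$ on the two sides of $\{y_1=x_1\}$. To do so, subtract the divergence of a multiple of $\zeta(y_1-x_1)\psi(y')e_1$, where $\psi$ is a bump function supported in $\{|y'-\xi|\le\theta\}$. This is needed only if $|x_1|<7/2$. Then solve the divergence equation separately in the two boxes forming $\square(5)\cap\{|y_1-x_1|>\frac14\}$. Property (5.7) follows from Lemma 4.1(iii) near the tube, and from Lemma 4.1(i) near the boxes.

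### 5.2. Closing the induction

For $0\le s\le1$ put
$$\rho^s=\rho_j-s\sum_c\operatorname{div}Y_c,\qquad X_s=\frac1{\rho^s}\sum_cY_c.$$
The time-one flow $\phi_j$ of $X_s$ carries $\rho_j$ to $\rho^1=\rho_{j+1}+\sum_cf_c^*$. In the same way, the flux $\sum_cY_c^*$ gives a flow $\phi_j'$ carrying $\rho^1$ to $\rho_{j+1}$. Define
$$h'=(\phi_j)_*h_j,\qquad h_{j+1}=e^\tau\Big(h'+\sum_c\chi_cJ_c\Big),$$
where the function $\tau$ is chosen so that the volume density of $h_{j+1}$ is $\rho_{j+1}$.

We check (I$_{j+1}$) at a point $y_0\in\square_{c_0}(7)$, in the coordinates of $c_0$. Within distance $1/2$ of $y_0$, only cells with $y_0\in\square_c(7)$ contribute. Taking suprema over these cells, put
$$|v|_p=\sup_c\sqrt{p_c(v)},\qquad\omega=\sup_c\omega_c,\qquad\|v\|=|v|_p+L\sqrt\omega\,|v|.$$
At $y_0$ this norm is comparable to the one in (I$_{j+1}$). Also $\|v\|\le o(1)|v|$, and $\sqrt\omega$ is Lipschitz with respect to $|\cdot|_p$.

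We have $|(g_c-g_{c_0})(v,w)|\lesssim|v|_p|w|_p$, and $\rho^s=1+o(1)$ in $C^2$. Therefore $X_s$ satisfies (5.4). It also satisfies (5.5), with $\sum_c\chi_c(\Xi_c-J_c)$ in place of $\chi(\Xi-J)$.

Let $\psi_s$ be the flow of $X$ from time $1$ back to time $s$, so that $h'=\psi_0^*h_j$. By (5.4), $|X|\le o(1)\sqrt\omega$ and $|\partial_kX|\le o(1)\|k\|$. By Grönwall's lemma, $\omega$ changes by a factor $1+o(1)$ along the trajectory of $y_0$, and
$$|d\psi_s(k)-k|+\|d\psi_s(k)-k\|\le o(1)\|k\|.\tag{5.8}$$
The vector $w_s=\partial_k\partial_l\psi_s$ solves $\dot w=\partial^2X(d\psi_sk,d\psi_sl)+\partial_wX$ with $w_1=0$. So (5.4) also gives
$$|\langle\partial_k\partial_l\psi_s,v\rangle|\lesssim\beta\big(\|k\|\,|l|+|k|\,\|l\|\big)\|v\|.\tag{5.9}$$

By (5.1) and (5.4), the Lie derivative satisfies
$$(\mathcal L_Xh_j)(v)=\partial_Xh_j(v,v)+2h_j(\partial_vX,v)=2\langle\partial_vX,v\rangle+o(1)\|v\|^2.$$
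Insert this in $h'=h_j-\int_0^1\psi_s^*(\mathcal L_{X_s}h_j)\,ds$, and use (5.5) and (5.8). At $y_0$ we obtain
$$\Big(h'+\sum_c\chi_cJ_c\Big)(v)=\Big(h_j+\sum_c\chi_c\Xi_c\Big)(v)+O(\beta/L)\|v\|^2=g_{c_0}(v)+O(AL^{-3/8})\|v\|^2.$$
The last equality uses $\Xi_c=g_c-h_j(x_c)$, (5.2) and Lemma 4.1(ii).

Differentiating $h'=\psi_0^*h_j$ and using (5.1), (5.8) and (5.9) gives $|\partial_kh'(v,w)|\lesssim\beta[k,v,w]$. The same bound holds for the derivative of $\sum_c\chi_cJ_c$, because $|J_c|\lesssim\beta L^2\omega$.

It remains to estimate $\tau$. We have
$$m\tau=2\log(\rho_{j+1}/\rho^1)-\log\det\Big(I+h'^{-1}\sum_c\chi_cJ_c\Big).$$
The first term and its gradient are $O(\beta\omega)$, by (5.6). The second term and its gradient are $o(1)\omega$, because $J_c$ is $g_c$-traceless and $h'-g_c$ is $o(1)$ in $C^1$. So the factor $e^\tau$ adds only $O(\beta/L^2)$ to the constants in the two estimates.

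We have proved (I$_{j+1}$) with $CAL^{-3/8}$ in place of $A$, and with $CAL^{1/8}$ in place of $A\sqrt L$. For large $L=L(m)$ the induction closes.

### 5.3. Summing the distortion

Now $L$ and $A$ are fixed, and constants may depend on them. The map
$$\Phi_N=\phi'_{N-1}\circ\phi_{N-1}\circ\dots\circ\phi_0'\circ\phi_0$$
carries $\rho_0$ to $\rho_N$.

**Proposition 5.1.** *Uniformly in $N$, we have $\Phi_N^*h_N-h_0=O(\varepsilon h_0)$.*

*Proof.* Follow an orbit $y_j'=\phi_j(y_j)$, $y_{j+1}=\phi_j'(y_j')$. Let $\gamma_j$ be the sum of two suprema over cells of level $j+1$:

- the supremum of $\omega_c(y_j')$ over cells with $y_j'\in\square_c(7)$;
- the supremum of $\eta_c$ over cells for which $\operatorname{supp}Y_c^*$ meets the trajectory from $y_j'$ to $y_{j+1}$, or zero if there are none.

The map $\phi_j$ is an isometry from $h_j$ to $h'$. At $y_j'$, the metrics $h'$ and $h_{j+1}$ agree within a factor $1+O(\gamma_j)$. The differential of $\phi_j'$ at $y_j'$ distorts $h_{j+1}$ by at most such a factor. So it suffices to prove $\sum_j\gamma_j\lesssim\varepsilon$.

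Step $j$ moves the point by $O(\sqrt{\varepsilon\gamma_j})$ in cell coordinates. Put $x=y_N$. By (F2), in the coordinates of a level $j+1$ cell containing $y_j'$,
$$|x-y_j'|+|x-y_{j+1}|\lesssim\sum_{j\le i<N}2^{j-i}\sqrt{\varepsilon\gamma_i}=o(1).$$
By (5.7), the second supremum in $\gamma_j$ is therefore $O(D(x,r_{j+1}))$. For the first, Lemma 4.1(i) gives $\omega_c(y_j')\lesssim D(x,r_{j+1})+\varepsilon|x-y_j'|^2$. Hence
$$\gamma_j\lesssim D(x,r_{j+1})+\varepsilon^2\sum_{j\le i<N}2^{j-i}\gamma_i.$$
Sum over $j<N$, absorb the last term, and apply Proposition 3.1(a) at the single point $x$. ∎

Our manifold is smooth and $u$ is a diffeomorphism. So as $N\to\infty$, the forms $g_c$ of level $N$ converge uniformly to $g$. Also $\rho_N\to\nu$ uniformly, with gradients bounded independently of $N$. By (I$_N$) and Proposition 5.1, for large $N$,
$$\Phi_N^*g-h_0=O(\varepsilon h_0),\qquad\Phi_N^*\mathrm{vol}=f_N\,\rho_0\,dy,\tag{5.10}$$
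where $f_N=(\nu/\rho_N)\circ\Phi_N$ is bounded in $C^1$ and tends to $1$ in $C^{1/2}$.

## 6. Existence of the maps in Theorems A and B

We use Moser's correction [Mo]. Let $\varrho_0,\varrho_1$ be smooth densities on $\mathbb S^n$ of equal mass, with values in $[\frac12,2]$. Solve $\Delta w=\varrho_0-\varrho_1$. The flow of $\nabla w/((1-s)\varrho_0+s\varrho_1)$ carries $\varrho_0$ to $\varrho_1$. By Schauder estimates, the $C^1$ norm of this field is at most
$$C\|\varrho_0-\varrho_1\|_{C^{1/2}}\big(1+\|\varrho_0\|_{C^1}+\|\varrho_1\|_{C^1}\big).$$
The same holds in the interior of a Euclidean ball, with no mass condition.

Thus a Jacobian factor $f_N$ as in (5.10) can be removed with distortion tending to zero as $N\to\infty$. A factor that is $1+O(\varepsilon)$ in $C^1$ can be removed with distortion $O(\varepsilon)$. On the sphere, a constant factor remains.

**Proof of Theorem B.** Multiply distances by $1000$. By volume stability and the existence of harmonic splitting maps [Co, CC1], (H) holds with a parameter that tends to zero with $\varepsilon$. Normalize $u(o)=0$. Apply (5.10), and remove $f_N$ and then $\rho_0$. This gives a volume-preserving embedding of $\mathbb B_4$ whose differential is $(1+o(1))$-bi-Lipschitz and which is $o(1)$-close to $u^{-1}$. Its image contains $B_3(o)$, and hence all minimizing geodesics between points in the image of $\mathbb B_1$. Restrict to $\mathbb B_1$ and scale back. ∎

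**Existence in Theorem A.** We may assume that $M$ is not the unit sphere. We apply the construction equivariantly to the cone $\mathcal C=((0,\infty)\times M,\;dt^2+t^2g)$, which has dimension $m=n+1$.

*Eigenvalues.* By Bishop–Gromov, the distribution function of $d(p,\cdot)$ under normalized volume is within $O(\varepsilon)$ of the spherical one. The form $\mathcal D(f)=\operatorname{av}|\nabla f|^2-n\operatorname{Var}f$ therefore satisfies $\mathcal D(\cos d(p,\cdot))\lesssim\varepsilon$. It is nonnegative by Lichnerowicz's theorem. By [Co], there are $n+1$ such functions with covariance matrix $I/(n+1)+o(1)$. On their span $\mathcal D\lesssim\varepsilon\operatorname{Var}$. Hence
$$n\le\lambda_1\le\dots\le\lambda_{n+1}\le n+C\varepsilon.$$

Take corresponding eigenfunctions $v_i$ with $\operatorname{av}v_iv_k=\delta_{ik}/(n+1)$. Put $u^i=t^{\alpha_i}v_i$, where $\alpha_i>0$ and $\alpha_i(\alpha_i+n-1)=\lambda_i$. These functions are harmonic on $\mathcal C$, and $\alpha_i=1+O(\varepsilon)$.

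*Verification of (H).* The cone has $\mathrm{Ric}\ge0$. Since $\operatorname{diam}M<\pi$, minimizing geodesics avoid its vertex. By Bishop–Gromov, every ball has volume ratio at least $1-\varepsilon$.

For unit $a$, let $w$ be the restriction of $|\nabla(a\cdot u)|^2$ to $\{t=1\}$. Its mean is $1+O(\varepsilon)$. The functions $v_i$ and their gradients are uniformly bounded, so Bochner's formula on the cone gives $\Delta_Mw\ge-C\varepsilon$. Since $\int\Delta_Mw=0$, we get $\|\Delta_Mw\|_{L^1}\lesssim\varepsilon$. The uniform $L^1$ bound for the Green function of $M$ then yields $\operatorname{av}|w-1|\lesssim\varepsilon$. Thus (H) holds, with parameter $C\varepsilon$, at every point $o$ of the section $\Sigma=\{t=200\}$.

In $u$-coordinates, dilation by $\lambda$ is the *linear* map $\delta_\lambda=\operatorname{diag}(\lambda^{\alpha_i})$. By (F2), $u$ is a local diffeomorphism. Comparing points of $\Sigma$ with their dilates at distance one shows that $|u|$ is comparable to $1$ on $\Sigma$. The induced map from $M$ to $(\mathbb R^m\setminus0)/\delta\cong\mathbb S^n$ is a covering. So $u:\mathcal C\to\mathbb R^m\setminus0$ is a diffeomorphism.

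*Equivariance.* At level $j$, take cells centred on a maximal $r_j$-separated subset of $\Sigma$, together with all their dilates. Make every choice on these finitely many cells and transport it by dilation. Replace sums over cells by a finite sum of integrals against $d\lambda/(\lambda r_j)$. Dividing bump functions by their total integral gives an equivariant partition of unity.

By homogeneity, the estimates need only be checked near $\Sigma$, where only dilation factors close to one occur. Such dilations transform $G$ exactly, and they change radii, $D$ and $\mathcal P$ by bounded factors. In particular $d_c\lesssim\inf_{\Omega_c}D$ still holds. The cells of one level that meet a given cell of that level have bounded total measure. Sections 4 and 5 therefore apply with different dimensional constants.

For the initial metric, define $\Theta(\lambda\vartheta)=\delta_\lambda\vartheta$ for $\vartheta\in\mathbb S^n$. On any fixed annulus, $\Theta$ is $O(\varepsilon)$-close to the identity in $C^3$. Let $h_0$ be the conformal multiple of $\Theta_*g_{\rm Euc}$ with density $\rho_0$. It is homogeneous and satisfies (I$_0$).

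The maps $F=u^{-1}\circ\Phi_N\circ\Theta:\mathbb R^m\setminus0\to\mathcal C$ are diffeomorphisms that commute with dilations. By (5.10), for large $N$ their differentials are $(1+O(\varepsilon))$-bi-Lipschitz. On $\mathbb S^n$, the Jacobian $\operatorname{Jac}F$ is $f_N$ times a function that is $1+O(\varepsilon)$ in $C^1$.

*Restriction to the link.* Write $F(\vartheta)=(t(\vartheta),T_0(\vartheta))$ for $\vartheta\in\mathbb S^n$. Then $T_0$ is a diffeomorphism. Since $dF(\partial_r)=t\,\partial_t$, we have $t=1+O(\varepsilon)$. For a unit tangent vector $v$,
$$t\,dt(v)=\langle dF(\partial_r),dF(v)\rangle=O(\varepsilon).$$
Hence $t=1+O(\varepsilon)$ in $C^1$, and $|dT_0(v)|=1+O(\varepsilon)$. Finally, $\operatorname{Jac}T_0=t^{-m}\operatorname{Jac}F$. For large $N$, two Moser corrections make this Jacobian constant, with total distortion $O(\varepsilon)$. The resulting map is $T$. ∎

## 7. Optimality in Theorem A

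Let $n\ge3$. As in [Ar], we test with spherical harmonics concentrated near a great circle. On $\mathbb R^{n+1}$ consider the norm
$$\psi(x)=\Big(\tfrac1{100}(x_1^2+x_2^2)+x_3^2+\dots+x_{n+1}^2\Big)^{1/2}.$$
On the unit sphere, $Z=\nabla^2\psi+\psi\,g_{\rm can}$ is nonnegative, and $\operatorname{tr}Z=\Delta_{\mathbb R^{n+1}}\psi\ge n-2$.

Put $\varphi=\frac15-\psi$ and $g_s=e^{2s\varphi}g_{\rm can}$. The conformal change formula gives
$$\frac d{ds}\Big|_{s=0}\big(\mathrm{Ric}_{g_s}-(n-1)g_s\big)=(n-2)Z+\Big(\operatorname{tr}Z-\tfrac25(n-1)\Big)g_{\rm can}>0.$$
So for small $s>0$ we have $\mathrm{Ric}_{g_s}>(n-1)g_s$, and the relative volume deficit satisfies $0<\varepsilon_s\le Cs$.

Let $f=\operatorname{Re}(x_1+ix_2)^k$. The logarithmic derivative of its Rayleigh quotient at $s=0$ is
$$(n-2)\frac{\int\varphi|\nabla f|^2}{\int|\nabla f|^2}-n\frac{\int\varphi f^2}{\int f^2}.$$
As $k\to\infty$, both weights concentrate on the circle $x_1^2+x_2^2=1$, where $\varphi=1/10$. The expression therefore tends to $-1/5$.

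Fix $k$ large. First-order perturbation of the eigenvalue $k(k+n-1)$ gives an index $i$ with $\lambda_i(g_s)\le(1-s/10)\,\lambda_i(g_{\rm can})$ for small $s>0$. If $T:(\mathbb S^n,g_{\rm can})\to(\mathbb S^n,g_s)$ is Lipschitz and preserves normalized volume, Milman's contraction principle [Mi] states that $\lambda_i(g_{\rm can})\le\operatorname{Lip}(T)^2\lambda_i(g_s)$. Hence $\operatorname{Lip}(T)\ge1+c_n\varepsilon_s$. ∎
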